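\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}

\def\rmlabel{\upshape({\itshape \roman*\,})}
\newcommand{\rb}{\xrightarrow{\text{\rm rb}}}
\newcommand{\mrb}{m_{\operatorname{rb}}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\GG}{\mathbb G}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Irrationality and undecidability of anti-Ramsey thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For graphs $G$ and $H$, write $G\rb H$ when each proper edge colouring of $G$ contains a rainbow copy of $H$. Finding the threshold for $G(n,p)\rb H$ is the last open case of the constrained Ramsey problem for random graphs. We prove that it has no algorithmic solution: it is undecidable whether, for a given graph $H$ and a given rational $\alpha$, this threshold is $n^{-\alpha+o(1)}$. We also construct, for every $k\geq2$, a graph whose threshold is $n^{-\alpha+o(1)}$ with $\alpha$ algebraic of degree $k$.
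\end{abstract}

\maketitle

\section{Introduction}

For graphs $G$ and $H$, we write $G\rb H$ when each proper colouring of $E(G)$ contains a \emph{rainbow} copy of $H$, meaning a copy whose edges have pairwise distinct colours. This is the \emph{anti-Ramsey property}, first studied in the binomial random graph $G(n,p)$ by R\"odl and Tuza~\cite{RT}. Being increasing, it has a threshold $\hat p(H)$ by~\cite{BT}. That is, it holds with high probability when $p\gg\hat p(H)$ (the \emph{$1$-statement}) and fails with high probability when $p\ll\hat p(H)$ (the \emph{$0$-statement}).

Thresholds of this kind are usually expressed through the densities
\[
m(H)=\max_{J\subset H,\ v(J)\geq1}\frac{e(J)}{v(J)}
\qquad\text{and}\qquad
m_2(H)=\max_{J\subset H,\ v(J)\geq3}\frac{e(J)-1}{v(J)-2},
\]
the model being the random Ramsey theorem of R\"odl and Ruci\'nski~\cite{RR}. We also need
\[
\mrb(H)=\inf\{m(F)\,:\,F\rb H\}.
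\]
Bollob\'as~\cite{Bo} proved that the threshold for containing a fixed graph $F$ with at least one edge is $n^{-1/m(F)}$. Hence
\begin{equation}\label{eq:local}
\hat p(H)\leq n^{-1/\mrb(H)+o(1)}.
\end{equation}

The anti-Ramsey property is the case $H_1=K_{1,2}$ of the \emph{constrained Ramsey property}, which asks for a monochromatic $H_1$ or a rainbow $H_2$ in every edge colouring. The latter can hold only if $H_1$ is a star or $H_2$ is a forest. Collares, Kohayakawa, Moreira and Mota~\cite{CKMM} found its threshold when $H_2$ is a forest, and singled out the remaining case as the main open question. Behague, Hancock, Hyde, Letzter and Morrison~\cite{BHHLM} answered it for stars with at least three edges. What is left is to determine $\hat p(H)$.

Kohayakawa, Konstadinidis and Mota~\cite{KKM14} showed that $\hat p(H)=O(n^{-1/m_2(H)})$. This is tight for cycles and cliques on at least five vertices~\cite{BCMP,KMPS,NPSS}, for certain sparse graphs~\cite{BHHLM} and, by a theorem of Kuperwasser~\cite{Ku}, whenever $m_2(H)\geq19$. It is not tight in general, and infinite families of exceptions appear in~\cite{AMMMMM,KKM18}. All the thresholds determined in these papers are rational powers of $n$. Our first result shows that no formula given by a ratio of vertex and edge counts can cover every graph.

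\begin{theorem}\label{thm:irr}
For every integer $k\geq2$ there are a $2$-degenerate graph $H$ and an algebraic number $\alpha$ of degree $k$ such that
\[
\hat p(H)=n^{-\alpha+o(1)}\qquad\text{and}\qquad\mrb(H)=1/\alpha.
\]
\end{theorem}

In particular, the infimum defining $\mrb(H)$ need not be attained, unlike the corresponding infimum over forests in~\cite{CKMM}. Our second result shows that the general problem contains the halting problem.

\begin{theorem}\label{thm:und}
There is an algorithm that, given a two-counter machine, outputs a $2$-degenerate graph $H$ and a rational $\alpha$ with the following properties.
\begin{enumerate}[label=\rmlabel]
\item If the machine does not halt, then $\hat p(H)=n^{-\alpha+o(1)}$ and $\mrb(H)=1/\alpha$.
\item If the machine halts, then $\mrb(H)<1/\alpha$, and so $\hat p(H)=O(n^{-\alpha-c})$ for some $c>0$.
\end{enumerate}
\end{theorem}

A two-counter machine has finitely many states and two non-negative integer counters, initially zero, which it can increment, decrement and test for zero. Whether such a machine halts is undecidable~\cite{Mi}. Therefore no algorithm decides, given $H$ and a rational $\alpha$, whether $\hat p(H)=n^{-\alpha+o(1)}$. The same goes for the deterministic question of whether some graph $F$ with $m(F)<1/\alpha$ satisfies $F\rb H$.

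Both theorems follow from Theorem~\ref{thm:sim}, which turns a program on weighted graphs into a single graph $H$. We work at densities slightly below $n^{-1/2}$. One part of $H$ uses up almost exactly $D$ prescribed colours, for a large constant $D$, so that a colouring can in effect delete a subgraph of maximum degree about $D$. Such deletions can confine certain vertices of $H$ to rare vertices of the host graph, and can then encode a truth assignment on tuples of rare vertices. The estimates involved have error terms, which would blur the exponent. We remove them by letting the encoded formula count: $(\log D)^{O(1)}$ clauses suffice to prescribe the exact size of a structure with $\Theta(D^3)$ vertices.

Some ingredients are borrowed. Ranking the edges of a tree by numbers of descendants is the descendant colouring of~\cite[Appendix~B]{CKMM}, and the count in Observation~\ref{obs:pages} is used for books in~\cite{AMMMMM}. Our use of closures and of an infinite host graph follows the study of zero-one laws in sparse random graphs~\cite{BS,SS}. The source of irrationality is a version of von Neumann's growth model~\cite{vN}.

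In Section~\ref{sec:prog} we state Theorem~\ref{thm:sim} and deduce Theorems~\ref{thm:irr} and~\ref{thm:und}. The graph $H$ is constructed in Section~\ref{sec:H}. Sections~\ref{sec:one} and~\ref{sec:zero} contain the $1$-statement and the $0$-statement, and Section~\ref{sec:open} lists open problems.

\section{Programs on weighted graphs}\label{sec:prog}

A \emph{weighted graph} is a finite set $P$ with a weight $\omega(xy)\geq0$ on each pair of distinct elements. We write $x\sim_\lambda y$ if $x\neq y$ and $\omega(xy)\geq\lambda$. For $X\subset P$ and a real $\theta$, let $\omega(X)$ be the total weight of the pairs in $X$, and put
\[
\delta_\theta(X)=\theta|X|-\omega(X).
\]

A \emph{program} is a finite list of rules, as in Datalog. A rule has one or more premises, each of the form $x\neq y$, or $x\sim_\lambda y$ with $\lambda$ a positive rational, or $R(x_1,\dots,x_j)$ with $R$ a relation symbol and $j\geq1$. Its conclusion is either of the last form or the word \emph{accept}. To run a program on a weighted graph, start with empty relations and repeatedly apply the rules, substituting elements of $P$ for the variables. The program \emph{accepts} if \emph{accept} is derived.

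\begin{theorem}\label{thm:sim}
Given a program $\Phi$ and a rational $0<\eps\leq1/100$, one can compute a $2$-degenerate graph $H$ and positive integers $T$ and $\Lambda$ such that the following holds for every real $\theta\in[1-\eps,1+\eps]$, where
\[
\mu(\theta)=2-\frac1{T+\theta\Lambda}.
\]
\begin{enumerate}[label=\rmlabel]
\item\label{it:one} If $\Phi$ accepts a weighted graph in which $\delta_\theta(X)>0$ for all non-empty $X$, then $\mrb(H)<\mu(\theta)$.
\item\label{it:zero} Call a weighted graph \emph{$M$-sparse} if $\delta_\theta(X)\geq-9\eps$ whenever $|X|\leq M$. If, for some $M$, the program $\Phi$ accepts no $M$-sparse weighted graph, then $G(n,n^{-1/\mu(\theta)})\rb H$ fails with high probability.
\end{enumerate}
\end{theorem}

Both of our programs follow walks. Put $\eta=2-20\eps$. A \emph{walk} is a sequence $x_0,\dots,x_j$ with $j\geq1$ and $x_{i+1}\neq x_{i-1}$, together with \emph{costs} $\lambda_1=\eta$ and $\lambda_2,\dots,\lambda_j\geq1-\eps$ such that $x_{i-1}\sim_{\lambda_i}x_i$ for all $i$. Its \emph{value} is $(j+1)\theta-\sum_i\lambda_i$. A walk with one step has value in $[18\eps,22\eps]$, and a further step of cost $\lambda$ adds $\theta-\lambda$ to the value.

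\begin{observation}\label{obs:walk}
In an $M$-sparse weighted graph, a walk that is a path on fewer than $M$ vertices has value at least $-9\eps$. If its value is also at most $1/2$, then every extension by one step is a path, and no such step has cost $\eta$.
\end{observation}

\begin{proof}
The value is an upper bound for $\delta_\theta$ on the vertex set of the path. A step closing a cycle would give a set with $\delta_\theta\leq-1/2+\eps$, and a step of cost $\eta$ to a new vertex would give a set with $\delta_\theta\leq-1/2+21\eps$. Both bounds are below $-9\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:irr}]
Let $\eps=1/(200k)$. The program has one relation, of arity $2k$, which stores the last two vertices of $k$ walks. It starts from any $k$ walks with one step. For $i<k$, \emph{move $i$} extends walk $i$ by a step of cost $1-\eps$ and walk $i+1$ by a step of cost $1+\eps$. \emph{Move $k$} extends walk $k$ by a step of cost $1-\eps$ and walk $1$ by two steps of cost $1+\eps$. The program accepts if walk $1$ can be extended by a step of cost $\eta$.

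The steps in a move change the values by $u=\theta-1+\eps$ or by $-v$, where $v=1+\eps-\theta$. Let $\gamma=2^{1/k}$. The equation $u=\gamma v$ has the solution
\[
\theta^*=1+\eps\,\frac{\gamma-1}{\gamma+1}.
\]

Suppose that $1-\eps\leq\theta<\theta^*$, and run the program on an $M$-sparse weighted graph with $M$ large. Let $d_i$ be the value of walk $i$. The sum $\sum_i\gamma^id_i$ is initially at most $44k\eps$, and each move lowers it by at least $\gamma v-u>0$. As long as the walks are paths on fewer than $M$ vertices, every $d_i$ is at least $-9\eps$. Hence every $d_i$ is at most $62k\eps<1/2$, and the number of moves made is bounded independently of $M$. By Observation~\ref{obs:walk} and induction, the walks remain paths and the program does not accept.

Now suppose that $\theta^*<\theta\leq1+\eps$. In round $\tau=1,2,\dots$, make those moves $i$ for which $\lfloor\gamma^{-i}\tau\rfloor>\lfloor\gamma^{-i}(\tau-1)\rfloor$. A run of consecutive steps of walk $i$ that spans $j$ rounds changes its value by at least
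\[
j\gamma^{-i}(u-\gamma v)-3u-2v\geq j\gamma^{-i}(u-\gamma v)-6\eps.
\]
After many rounds, end walk $1$ with a step of cost $\eta$. Realise the walks as disjoint paths with weights equal to the costs, and give all other pairs weight zero. This weighted graph is accepted. A subpath with at most one edge of weight $\eta$ has $\delta_\theta\geq12\eps$, and the whole first path has $\delta_\theta>0$ if there are enough rounds. So $\delta_\theta$ is positive on all non-empty sets.

Letting $\theta$ tend to $\theta^*$ from both sides, Theorem~\ref{thm:sim} and~\eqref{eq:local} give the result with $\alpha=1/\mu(\theta^*)$. Since $\mathbb Q(\alpha)=\mathbb Q(\gamma)$, this number has degree $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:und}]
Let $\eps=1/100$. The program derives $R(x_0,x_1,y,y')$ whenever there is a walk with first step $x_0x_1$ and last step $yy'$ in which all steps after the first have cost $1$. It accepts if such a walk can be extended by a step of cost $\eta$. It also has a relation $R_i(x_0,x_1,y_1,y_2)$ for each state $i$ of the machine, where $y_1$ and $y_2$ represent the counters. The initial state is derived with $y_1=y_2=x_0$ whenever $x_0\sim_\eta x_1$. An increment replaces $y$ by any $y'$ with $R(x_0,x_1,y,y')$, a decrement does the reverse, and a zero test requires $y=x_0$. The program also accepts on reaching the halting state. Take $H$ from Theorem~\ref{thm:sim} and let $\alpha=1/\mu(1)$.

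If the machine halts, then the program accepts a sufficiently long path with weights $\eta,1,\dots,1$. On this path $\delta_\theta$ is positive for $\theta=1$, and hence for some $\theta<1$. Thus $\mrb(H)<\mu(1)$.

Suppose that the machine does not halt. For $\theta>1$, a long path with weights $\eta,1,\dots,1,\eta$ is accepted and has positive $\delta_\theta$. So $\mrb(H)\leq\mu(1)$. For $\theta<1$, consider an $M$-sparse weighted graph with $M$ large. Values now decrease by $1-\theta$ at each step. By Observation~\ref{obs:walk}, the walks defining $R$ are paths of bounded length with no extension of cost $\eta$. If two different ones had the same first step and the same last vertex, then their union would contain a cycle, giving a set with $\delta_\theta\leq1-\eta<-9\eps$. So, for fixed $x_0$ and $x_1$, every vertex reached has a well-defined position, and only $x_0$ has position $0$. Reading positions as counter values, every derived fact about an $R_i$ is a configuration reached by the machine. Hence the program does not accept, and we conclude by Theorem~\ref{thm:sim} and~\eqref{eq:local}.
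\end{proof}

\section{The graph $H$}\label{sec:H}

From now on we prove Theorem~\ref{thm:sim}. Fix an integer $C\geq700/\eps$ such that $C\lambda/3$ is an integer for every $\lambda$ occurring in $\Phi$. Let $q$ be a large integer and put
\[
\Lambda=Cq^2\qquad\text{and}\qquad D=3q-\lceil5q^{0.6}\rceil,
\]
so that $3q\geq D+2D^{0.6}$. Asymptotic notation refers to $q\to\infty$, with constants depending only on $\Phi$ and $\eps$. All these constants are effective, so a suitable $q$ can be computed.

\subsection{Pages and bushes}

A \emph{page} of a pair $\{x,y\}$ is a common neighbour $u$, and its \emph{edges} are $ux$ and $uy$. Two pages \emph{clash} if an edge of one has the same colour as an edge of the other. The following is immediate.

\begin{observation}\label{obs:pages}
In a proper colouring, each colour appears on at most two pages of a given pair, and each page clashes with at most two others. Hence any $3j+1$ pages include $j+1$ of which no two clash.
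\end{observation}

To \emph{tie} pages $u_1,\dots,u_j$, where $j\in\{2,3\}$, is to give $xu_i$ and $yu_{i+1}$ a common colour for each $i\in\mathbb Z_j$, using $j$ different colours. Tied pages clash pairwise. To tie a larger set of pages is to split it into triples and at most one smaller group, and to tie each group with new colours. A single page just receives two new colours.

Fix two vertices $z$ and $z'$. A \emph{bush} consists of a rooted tree of height at most $3$ and one edge from each vertex of the tree to $\{z,z'\}$, subject to two conditions. The root, called the \emph{top}, is joined to $z$. All vertices of a branch at the top are joined to the same vertex of $\{z,z'\}$, called their \emph{side}. By the vertices of a bush we mean those of its tree.

The \emph{trail} of a vertex consists of its path to the top and the edges from this path to $\{z,z'\}$. Given a proper colouring, two siblings are \emph{compatible} if the union of their trails is rainbow. Every vertex at depth $3$ is \emph{certified}. A vertex at depth $1$ or $2$ is certified if the compatibility graph on its certified children has chromatic number greater than $q$. The top is \emph{certified on side $s$} if the same holds for its children on side $s$, and \emph{certified} if it is certified on both sides. A bush is \emph{forcing} if its top is certified in every proper colouring.

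Let $B$ be a forcing bush with as few vertices as possible, and let $T$ be its number of vertices. By the next lemma, $B$ exists and can be found by a finite search.

\begin{lemma}\label{lem:bush}
We have $54q^3\leq T\leq54q^3+O(q^2)$. In $B$, every vertex at depth $1$ or $2$ has more than $3q$ children, and the top has more than $3q$ children on each side.
\end{lemma}

\begin{proof}
Consider the bush in which all these numbers of children equal $3q+11$. Suppose that a vertex at depth at most $2$ has a rainbow trail. This trail has at most five edges, so at least $3q+1$ of its children (on each side, for the top) have rainbow trails. Among them, $q+1$ are pairwise compatible by Observation~\ref{obs:pages}. By induction from the leaves, this bush is forcing, which gives the upper bound.

A vertex with at most $3q$ children is not certified once these children are tied. The same holds for each side of the top, which proves the assertion about the top. Suppose that a vertex $u$ of $B$ at depth $1$ or $2$ has at most $3q$ children. Delete $u$ and its descendants, and use minimality to colour the rest so that the top is not certified. Extend this with new colours, tying the children of $u$. Then $u$ is not certified, and so neither is the top, a contradiction. The lower bound on $T$ follows.
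\end{proof}

We write
\[
L=T+\theta\Lambda,\qquad\text{and note that}\qquad2D^3<L\leq2D^3+O(D^{2.6}).
\]
For a vertex set $X$ in a graph, put $\kappa(X)=2|X|-e(X)$. Then $e(X)<\mu(\theta)|X|$ if and only if $|X|<L\kappa(X)$, and the same holds with weak inequalities.

\subsection{Clauses}

A \emph{pattern} is a graph formed by $z$ and $z'$, some \emph{tops} joined to $z$, and further vertices, each joined to exactly two earlier vertices. We introduce the following patterns, each with a condition on unknown relations and functions.

\begin{enumerate}[label=\upshape(C\arabic*)]
\item\label{C1} For $s\in\{z,z'\}$ and $i\in\{0,1,2\}$, the pattern is the union of the trails of two siblings $y$ and $y'$ at depth $i+1$ on side $s$, with parent $u$. The condition is
\[
A_{s,i+1}(y)\ \wedge\ A_{s,i+1}(y')\ \wedge\ \varphi_{s,i}(y)=\varphi_{s,i}(y')\quad\Longrightarrow\quad A_{s,i}(u).
\]
Here $\varphi_{s,i}$ takes values in $\mathbb Z_q$, and $A_{s,3}$ is always true.
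\item\label{C2} For each $\lambda$ in $\Phi$, the pattern has two tops $x,x'$ and two further vertices $y,y'$ joined to both. The condition is that $\varphi_\lambda(y)=\varphi_\lambda(y')$ implies $E_\lambda(x,x')$. Here $\varphi_\lambda$ takes values in $\mathbb Z_{q_\lambda}$, where $q_\lambda=\lambda\Lambda/3-1$.
\item\label{C3} Take a rule of $\Phi$ and identify some of its variables, possibly none, in any way that keeps apart the two sides of each premise $x\neq y$ or $x\sim_\lambda y$. The pattern has one top for each remaining variable. The condition is that, if all the tops satisfy $A_{z,0}$ and $A_{z',0}$, then the rule holds, with $\sim_\lambda$ read as $E_\lambda$ and \emph{accept} read as false.
\end{enumerate}

There are $O(1)$ conditions. Represent a function with values in $\mathbb Z_j$ by $\lceil\log_2j\rceil$ unary relations, read as a binary number modulo $j$. Each condition is then a Boolean circuit of size $(\log D)^{O(1)}$. We apply Tseitin's standard translation, introducing for each gate a relation symbol whose arguments are the vertices of the pattern other than $z$ and $z'$.

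This produces $\nu=(\log D)^{O(1)}$ \emph{clauses}. Each has a pattern and is a disjunction of at most three \emph{literals} $R(\bar x)=\beta$, where $\beta\in\{0,1\}$ and $\bar x$ is a tuple of vertices of the pattern other than $z$ and $z'$. On any family of labelled copies of the patterns that fix $z$ and $z'$, the conditions can be satisfied if and only if the clauses can.

By repeating arguments, we may assume that all symbols $R$ have the same arity $O(1)$. We name them by distinct binary strings of a common length $O(\log\log D)$. If $R$ has name $i_1\dots i_j$ and $g_0,g_1$ are distinct vertices, define the \emph{word}
\[
W(g_0,g_1,R,\bar x)=(g_0,g_0,g_0,g_0,g_0,g_1,\bar x,g_{i_1},\dots,g_{i_j}).
\]
Its length is $\ell=O(\log\log D)$. A \emph{chain} for a word $(x_1,\dots,x_\ell)$ is a path $v_0\dots v_\ell$ together with the edges $v_0z$ and $v_ix_i$ for $1\leq i\leq\ell$.

To impose all the clauses with one graph, we use \emph{guards} $h_0,\dots,h_{\nu-1}$. Assign to the clauses, bijectively, the triples
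\[
(h_1;h_0,h_{\nu-1}),\qquad(h_0;h_j,h_{j+1})\quad(1\leq j\leq\nu-2),\qquad(h_{\nu-1};h_0,h_1).
\]
A triple $(g;a,a')$ is \emph{on} in a linear order if $g$ lies between $a$ and $a'$.

\begin{observation}\label{obs:guards}
In every linear order of the guards, some triple is on. Each triple is the only one that is on in some order.
\end{observation}

\begin{proof}
If the first and last triples are not on, then $h_0$ separates $h_1$ from $h_{\nu-1}$, and so it separates some $h_j$ from $h_{j+1}$. For the second assertion, insert $h_0$ into $h_1<\dots<h_{\nu-1}$ in each of the $\nu$ possible places.
\end{proof}

\subsection{The construction}

Put
\begin{gather*}
\sigma=\lceil D^{0.01}\rceil,\qquad t_1=\lceil D^{0.02}\rceil,\qquad t_2=\lceil D^{0.9}\rceil,\qquad b=\lfloor T/D^2\rfloor,\qquad r=2D-\sigma,\\
t=\big\lfloor\big(4T+4(1-\eps)\Lambda-40D^2\big)/3\big\rfloor.
\end{gather*}
Thus $b=(2+o(1))D$ and $t=(4/3+o(1))L$. A \emph{fork from $y$ over $s$} is a path on five new vertices, all joined to $s$, whose middle vertex is also joined to $y$. The graph $H$ has five parts.

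\begin{enumerate}[label=\upshape(H\arabic*)]
\item The \emph{skeleton}. Take a copy of the pattern of each clause, these copies sharing only $z$ and $z'$, and add the guards as new tops. For each literal $R(\bar x)=\beta$ of a clause with triple $(g;a,a')$, add a new \emph{spare} top $g'$ and put $g_\beta=g$ and $g_{1-\beta}=g'$. Then add a chain $v_0\dots v_\ell$ for $W(g_0,g_1,R,\bar x)$ on new vertices. We count $v_0$ as a top.
\item The \emph{markers}. From each top, add $t_1$ forks over $z$ and $t_1$ forks over $z'$.
\item The \emph{wings}. For each literal as above, add a vertex $y$ joined to $v_\ell$. From $y$, add $t_2$ forks over $a$ and $t_2$ forks over $a'$.
\item The $r$ \emph{absorbers}. Each consists of a new page $w$ of $\{z,z'\}$ and a double star with $b$ leaves at each end of its middle edge, all of whose vertices are joined to $w$.
\item\label{H5} A further $t$ pages of $\{z,z'\}$.
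\end{enumerate}

The graph $H$ is $2$-degenerate and does not depend on $\theta$. The skeleton has $k_0=(\log D)^{O(1)}$ edges. The first two parts together have at most $D^{0.03}$ edges, the first three at most $D^{0.91}$, and the first four at most $17D^2$.

\section{$1$-statement}\label{sec:one}

In this section we prove Theorem~\ref{thm:sim}~\ref{it:one}. Let $(P,\omega)$ be accepted and have positive $\delta_\theta$. By lowering weights, we may assume that every non-zero weight occurs in $\Phi$. Let $Q$ consist of a copy of $B$ with top $x$ for each $x\in P$, and of $\omega(xx')\Lambda$ new pages for each pair $xx'$.

We build an infinite graph $\GG$. Start with $z$, $z'$ and $3t+35D^2$ \emph{initial pages} of this pair. Add infinitely many copies of $Q$, sharing only $z$ and $z'$. A \emph{tree extension} is a tree on fewer than $L$ new vertices, each joined to exactly one old vertex. In each of infinitely many rounds, add infinitely many disjoint copies of every tree extension of the current graph.

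We claim that $L\kappa(X)-|X|>0$ for every finite non-empty $X\subset V(\GG)$. This holds in the initial graph, since $3t+35D^2+2<4L$. Adding a subtree with $j$ vertices, from a bush or from a tree extension, increases the quantity by at least $L-j>0$. Adding a part of a copy of $Q$ whose set of tops is $X'\neq\emptyset$ increases it by at least $(L-T)|X'|-\Lambda\omega(X')=\Lambda\delta_\theta(X')>0$. This proves the claim.

So every finite subgraph $F$ of $\GG$ has $m(F)<\mu(\theta)$. By compactness, applied to the relation of having the same colour, it suffices to show that $\GG\rb H$. Fix a proper colouring of $\GG$. A colour appears at most once at each vertex. Hence, given finitely many vertices and colours, all but finitely many copies of a tree extension (or of $Q$) avoid these vertices and avoid these colours on their edges to old vertices. We use this without further comment.

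The first lemma identifies the colours that the absorbers need.

\begin{lemma}\label{lem:absorb}
There are a finite vertex set $Z$, a set $I\subset[3D]$ and distinct colours $c_x$ $(x\in I)$ with the following property. Let $S$ be a set of at most $D$ colours such that
\begin{equation}\label{eq:slack}
s(x):=|S\cap\{c_i:i\in I,\ i\leq x\}|\leq\frac\sigma2+\frac{(x-D)^2}x\qquad\text{for all }x\in[3D].
\end{equation}
Then the union of the absorbers has a rainbow copy in $Z\cup\{z,z'\}$ that fixes $z$ and $z'$ and avoids $S$.
\end{lemma}

\begin{proof}
For $x\in[3D]$, let $\ell_x=\lfloor(T-21D^2)/(x+2)\rfloor$. Let $Y_x$ be the tree whose root is adjacent to $20D^2$ leaves and to $x+2$ further vertices, each with $\ell_x$ leaves of its own. It has fewer than $L$ vertices.

For each initial page $w$ and each $x$, choose a copy $Y_{w,x}$ of $Y_x$ with all its vertices joined to $w$. We require that the colours between $w$ and $Y_{w,x}$ appear on no edge incident to another chosen tree. If each tree is chosen at random from $M$ copies, then this fails for a given ordered pair of trees with probability at most $2L/M$. So it can be arranged by taking $M$ large. Let $Z$ consist of the initial pages and the chosen trees.

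The \emph{candidates} for $(w,x)$ are the colours of the $x+2$ non-pendant edges of $Y_{w,x}$, other than the colours of $wz$ and $wz'$. There are at least $x$ of them. A colour is \emph{popular} for $x$ if it is a candidate for at least $D^{3/2}$ pages $w$. Let $I$ be the set of those $x$ with at least $x$ popular colours, and greedily choose distinct popular colours $c_x$ for $x\in I$. If $x\notin I$, then every page has a candidate that is not popular for $x$.

Given $S$, discard the indices $x\in I$ with $c_x\in S$, and let $J$ consist of the first $r$ remaining elements of $[3D]$. For each $x\in J$ in turn, we choose an unused page $w$ and an edge $uu'$ of $Y_{w,x}$ with a candidate colour, where $u$ is the root. The five edges $wz,wz',wu,wu',uu'$ are then rainbow. We ask that they avoid $S$, all the $c_i$ and all the colours used so far, except that $uu'$ is to have colour $c_x$ if $x\in I$.

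There are $O(D)$ colours to avoid, and each excludes at most three pages through the first four edges. If $x\in I$, then we have $D^{3/2}$ pages to choose from. If $x\notin I$, then we use unpopular candidates, so each colour excludes at most $D^{3/2}$ further pages, out of more than $D^3$. In both cases the choice is possible.

Next we choose $b$ leaves at each $u'$, in decreasing order of $x$. These leaves are pages of $\{w,u'\}$. By the choice of the trees, each leaf already taken for another absorber excludes at most one of them. The other colours in use exclude $O(D)=O(b)$ leaves, and by Observation~\ref{obs:pages} it is enough that $3b$ remain. So we need $\ell_x/b\geq|\{i\in J:i>x\}|+O(1)$. This holds because, by~\eqref{eq:slack},
\[
|\{i\in J:i>x\}|=r-x+s(x)\leq\min\Big\{2D,\ \frac{D^2}x-\frac\sigma2\Big\},
\]
while $\ell_x/b\geq3D$ for $x<D/4$ and $\ell_x/b\geq D^2/x-O(1)$ for $x\geq D/4$. Finally, we choose $b$ leaves at each $u$ in the same way, using that $2br+O(D)<20D^2$.
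\end{proof}

All further vertices will be chosen outside $Z$, until we come to the absorbers. Put
\[
\Delta_1=\{c_x:x\leq D+D^{0.6}\}\qquad\text{and}\qquad\Delta_2=\{c_x:x\leq1.01D\}.
\]
A \emph{clean bush} is a copy of $B$ in $\GG$ with no colour of $\Delta_1$ on its edges to $z$ and $z'$.

A pair $\{a,a'\}$ is \emph{good} for a vertex $v$ if there are infinitely many disjoint trees of the following kind. The root $y$ is adjacent to $v$. For each $s\in\{a,a'\}$, it has at least $D/20$ children $u$ such that the colour of $yu$ is not in $\Delta_2$, and $u$ is the root of a complete $\lceil1.02D\rceil$-ary tree of height $2$ with all its vertices adjacent to $s$.

A pair is \emph{live} for a word $W$ if the following holds whenever at most $k_0$ colours and finitely many vertices are forbidden. There are a clean bush with top $v_0$ and a chain $v_0\dots v_\ell$ for $W$, meeting only in $v_0$ and containing no forbidden vertex, such that the chain is rainbow, it has no forbidden colour, and the pair is good for $v_\ell$.

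\begin{lemma}\label{lem:live}
For every word $W$, any three vertices of $\GG$ contain a pair that is live for $W$.
\end{lemma}

\begin{proof}
We first show that, for any fourth vertex $v$, one of the three pairs is good. Consider the tree extension whose root is joined to $v$ and has $\lceil0.6D\rceil$ children for each of the three vertices, each child carrying a tree of height $2$ as above. It has fewer than $2D^3<L$ vertices. In each copy, at most $1.01D$ edges at the root have a colour in $\Delta_2$, so two of the three vertices keep at least $D/20$ children each. Some pair does so in infinitely many copies.

Suppose that no pair is live. Forbid all the colours and vertices that witness this, and also the three given vertices. Consider the tree extension formed by $B$ and a complete $10k_0$-ary tree of height $\ell$ rooted at its top, whose $i$th level is joined to the $i$th letter of $W$. It has $T+D^{o(1)}<L$ vertices. Take a copy with no forbidden vertex in which the bush is clean and the edge from the top to $z$ has no forbidden colour. Descend greedily from the top. At each step at most $4k_0$ colours are forbidden or used, and each excludes at most two children. We obtain a rainbow chain with no forbidden colour, and one of the three pairs is good for its last vertex. This is a contradiction.
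\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}~\ref{it:one}]
Fix a copy of $Q$ whose bushes are clean. An \emph{instance} of a clause is a rainbow copy of its pattern in $Q$ that fixes $z$ and $z'$ and maps tops to tops. For each instance, fix a \emph{completion}. This consists of copies of the patterns of all the other clauses, disjoint from each other and from $Q$ apart from $z$ and $z'$, whose union with the instance is rainbow. We also require their tops to be the tops of disjoint clean bushes outside $Q$. Completions can be found greedily in new copies of $B$. For~\ref{C2}, we use as the second bush a tree extension with $10k_0$ extra leaves at its top, all joined to the first top.

Take an infinite sequence of tops of further disjoint clean bushes, whose edges to $z$ have colours not used in any instance or completion. There are finitely many atoms $R(\bar x)$ on the vertices of $Q$ and the completions. By Ramsey's theorem we may assume that, for each atom and all distinct members $g_0,g_1,a,a'$ of the sequence, whether $\{a,a'\}$ is live for $W(g_0,g_1,R,\bar x)$ depends only on the relative order of these four members.

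Apply Lemma~\ref{lem:live} to three members in the same interval determined by $g_0$ and $g_1$, and then to three members in different intervals. We obtain the following for each atom.
\begin{enumerate}[label=\upshape(\alph*)]
\item\label{it:off} The pair $\{a,a'\}$ is live whenever neither $g_0$ nor $g_1$ lies between $a$ and $a'$.
\item\label{it:on} For some $\beta\in\{0,1\}$, the pair is live in some relative order in which $g_\beta$ lies between $a$ and $a'$.
\end{enumerate}
Fix such a $\beta$ and give the atom the truth value $1-\beta$.

We claim that this assignment violates some instance. Suppose not. Then~\ref{C1} shows, by induction, that every certified vertex satisfies the corresponding relation $A_{s,i}$. Since $B$ is forcing, all tops of $Q$ satisfy $A_{z,0}$ and $A_{z',0}$. If $x\sim_\lambda x'$, then $\{x,x'\}$ has at least $3q_\lambda+3$ pages other than $z$. At most two clash with the page $z$, and the rest include $q_\lambda+1$ of which no two clash. So~\ref{C2} gives $E_\lambda(x,x')$. The patterns in~\ref{C3} are always rainbow, so every fact derived by $\Phi$ on $(P,\omega)$ is true in the assignment. This is impossible, as $\Phi$ derives \emph{accept}.

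We now embed $H$. Map the patterns to a violated instance and its completion. By Observation~\ref{obs:guards}, we can order the guards so that only the triple of the violated clause is on. Every literal $R(\bar x)=\beta$ of this clause is false, so~\ref{it:on} holds for its value of $\beta$. Insert its spare top into the order accordingly. Put the spare tops of the other clauses last, so that~\ref{it:off} applies. Map the guards and spare tops into our sequence in this order. Every literal now has a live pair, so we can choose the chains one at a time. This gives a rainbow skeleton in which every top has its own clean bush, and the pair of each literal is good for the end of its chain.

Embed the markers greedily in these bushes, avoiding $\Delta_1$ and all used colours. At each step there are more than $3q\geq D+2D^{0.6}$ children by Lemma~\ref{lem:bush}, and at most $|\Delta_1|+O(D^{0.03})$ are excluded.

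Next embed the wings greedily, avoiding $\Delta_2$ and all used colours. For each wing, take a tree from the definition of a good pair whose edges to $v_\ell$, $a$ and $a'$ avoid these colours. There are at least $D/20-o(D)$ choices for each middle vertex of a fork, and at least $0.01D-o(D)$ for each other vertex.

The set $S$ of colours used so far satisfies $|S\cap\Delta_1|\leq k_0$, $|S\cap\Delta_2|\leq D^{0.03}$ and $|S|\leq D^{0.91}$. Hence~\eqref{eq:slack} holds, and Lemma~\ref{lem:absorb} supplies the absorbers. At most $34D^2+r$ initial pages are now used or carry a used colour. At least $3t$ remain, and Observation~\ref{obs:pages} gives the $t$ pages required by~\ref{H5}.
\end{proof}

\section{$0$-statement}\label{sec:zero}

In this section we prove Theorem~\ref{thm:sim}~\ref{it:zero}. Let $G=G(n,n^{-1/\mu(\theta)})$. For every fixed $M'$, Markov's inequality shows that, with high probability, $|X|\leq L\kappa(X)$ for all sets $X$ of at most $M'$ vertices. We assume this for a large $M'$. It will only be applied to sets whose size is bounded in terms of $M$ and $D$.

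The \emph{closure} $\cl(X)$ is obtained from $X$ by repeatedly adding a vertex with at least two neighbours in the current set. Such additions do not increase $\kappa$, so
\begin{equation}\label{eq:cl}
|\cl(X)|\leq L\kappa(X).
\end{equation}
In particular, $\kappa(X)\geq1$ for non-empty $X$, and so any three vertices have at most five common neighbours.

\subsection{Bases and points}

A \emph{base} is a pair $\rho=\{z,z'\}$ with at least $3t-30D^2$ pages, and $z$ and $z'$ are its \emph{centres}. Let $K=K_\rho$ consist of the centres and the pages. By the choice of $t$ and $C$,
\begin{equation}\label{eq:K}
|K|\geq4L-8\eps\Lambda-71D^2\geq4L-9\eps\Lambda.
\end{equation}
Thus every set containing $K$ has $\kappa\geq4$. In particular, $K$ induces a complete bipartite graph, and $|\cl(K)\setminus K|=O(D^2)$.

Let $\Gamma=\Gamma_\rho$ be the graph induced by the vertices outside $K$ with a neighbour in $K$. The component of a vertex $u$ in $\Gamma$ lies in $\cl(K\cup\{u\})$, so it has at most
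\[
L^+:=L+9\eps\Lambda
\]
vertices. A spanning tree of the component and one edge to $K$ from each of its vertices already give $\kappa\leq5$ for its union with $K$. We deduce the following.

\begin{observation}\label{obs:extra}
Apart from these edges, a component of $\Gamma$ has at most one further edge inside it or to $K$. If it has one, then it has $O(D^2)$ vertices.
\end{observation}

Two distinct bases $\rho$ and $\rho'$ share at most five pages, so every set containing $K_\rho\cup K_{\rho'}$ has $\kappa\geq8$. It follows that $K_\rho$ and $K_{\rho'}$ are disjoint and have no edge between them, and that the closure of their union has $O(D^2)$ further vertices. These include all the vertices common to $\Gamma_\rho$ and $\Gamma_{\rho'}$.

Fix a rooted spanning tree in each component of $\Gamma$. In a rooted forest, the \emph{size} of a vertex is its number of descendants, itself included. A vertex is \emph{large} if its size is at least $D^2$, and \emph{small} otherwise. A \emph{point} of $\rho$ is a vertex of $\Gamma$ that is adjacent to a centre and has, for each centre $s$, more than $D$ large children adjacent to $s$.

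The component of a point $x$ has at least $2D^3$ vertices. So it is a tree, each of its vertices has exactly one neighbour in $K$, and it is disjoint from $\Gamma_{\rho'}$ for $\rho'\neq\rho$. Since $L^+=2D^3+O(D^{2.6})$, every other vertex of this component has $O(D^{0.6})$ large children, and in particular is not a point.

The \emph{territory} of $x$ is the subtree formed by all paths $xu_1\dots u_j$ in $\Gamma$ such that $u_1,\dots,u_j$ are adjacent to the same centre. Its vertices within distance $3$ of $x$, with their edges to the centres, form the \emph{bush of $x$}. Here the centre adjacent to $x$ plays the part of $z$.

\subsection{Supports}

Let $U_0$ be the set of all centres and points of all bases. Obtain $U_{i+1}$ from $U_i$ by adding every vertex with at least two neighbours in $U_i$, and choose two such neighbours as its \emph{supports}. The only support of a point is its adjacent centre, and centres have no supports. Put $U=U_{\ell+4}$.

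A subset of $U$ is \emph{complete} if it contains the supports of its vertices and, for each base, contains both centres or neither. The \emph{hull} of a set is the smallest complete set containing it. The hull of one vertex has $O(2^\ell)=(\log D)^{O(1)}$ elements. Let $V_\rho$ be the set of vertices of $U_\ell$ whose hull contains no base other than $\rho$. The sets $V_\rho$ are complete and pairwise disjoint.

\begin{lemma}\label{lem:support}
Every edge of $G[U]$ joins a vertex to one of its supports. Moreover, if $X\subset V_\rho$ and $|X|\leq D^{0.11}$, then $\cl(X)$ has $O(D^{2.8})$ vertices outside $K\cup V(\Gamma)$. If $u$ has a neighbour in $X$, then $\cl(X\cup\{u\})$ has at most $L+O(D^{2.8})$ such vertices.
\end{lemma}

\begin{proof}
Let $\bar X$ be the hull of at most $D^{0.11}$ vertices, and suppose that it contains $i$ bases and $j$ points. Then $i,j\leq D^{0.2}$. The edges from vertices to their supports give $\kappa(\bar X)\leq4i+j$. On the other hand, $\cl(\bar X)$ contains the sets $K$ of the $i$ bases and the components of the $j$ points. These are pairwise disjoint and have at least $(4i+j)L-O(D^{2.8})$ vertices in all. By~\eqref{eq:cl}, the set $\bar X$ spans no further edge. The other assertions also follow from~\eqref{eq:cl}, since adding $u$ increases $\kappa$ by at most $1$.
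\end{proof}

We record some consequences of the first assertion.
\begin{enumerate}[label=\upshape(S\arabic*)]
\item\label{S1} If $X$ is complete and $u\in U\setminus X$, then every neighbour of $u$ in $X$ is a support of $u$.
\item\label{S2} If a vertex has neighbours in two different sets $V_\rho$ and $V_{\rho'}$, then these neighbours are its supports. Indeed, there is no edge between the two sets, so the vertex lies in neither, and~\ref{S1} applies.
\item\label{S3} The pages of a base have its centres as supports. A vertex of a bush, other than the top, lies in $U_3$, and its supports are its side and its neighbour towards the top.
\item\label{S4} Let $x$ and $x'$ be points adjacent to the same centre $z$. We call their pages other than $z$ their \emph{links}. Links have supports $x$ and $x'$, and so they lie outside $K\cup V(\Gamma)$. By Lemma~\ref{lem:support}, two points have $O(D^{2.8})$ links.
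\end{enumerate}

\subsection{The colouring}

We colour $G$ in three steps, which use disjoint sets of colours.

\medskip\noindent\emph{Step 1: bushes and links.}
Colour the bush of each point properly with colours of its own. If it has fewer than $T$ vertices, then do this so that the top is not certified. For any two points $x$ and $x'$ adjacent to the same centre $z$, tie the page $z$ with two of their links, or with all of them if there are fewer. In doing so, keep the colours of $zx$ and $zx'$. Then tie the remaining links. Each link belongs to only one pair, so this partial colouring is proper.

\begin{lemma}\label{lem:assign}
For each centre $z$, with partner $z'$, there is a truth assignment $f_z$ that satisfies every clause on every rainbow copy of its pattern that fixes $z$ and $z'$ and maps the tops to points.
\end{lemma}

\begin{proof}
Such copies use only edges coloured in Step~1. Let $P$ be the set of certified points adjacent to $z$, and let $\omega(xx')$ be the number of links of $x$ and $x'$ divided by $\Lambda$. Given $X\subset P$ with $|X|\leq M$, take $K$, all links of pairs in $X$ and, for each $x\in X$, a subtree of its bush that contains $x$ and has $T$ vertices. The resulting set has $\kappa\leq4+|X|$. Hence
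\[
|K|+T|X|+\Lambda\omega(X)\leq(4+|X|)L,
\]
and~\eqref{eq:K} gives $\delta_\theta(X)\geq-9\eps$. So $\Phi$ does not accept $(P,\omega)$.

Interpret the relations of $\Phi$ as the facts derived on $(P,\omega)$, and let the $A_{s,i}$ record certification. Let $E_\lambda(x,x')$ mean that $x$ and $x'$ have at least $\lambda\Lambda$ links. Then~\ref{C3} holds. At each vertex that is not certified (on the given side, for a top), let $\varphi_{s,i}$ properly colour the compatibility graph on the certified children. Then~\ref{C1} holds. If $E_\lambda(x,x')$ is false, then there are at most $3q_\lambda+2$ links, and those not tied with $z$ form at most $q_\lambda$ groups. Let $\varphi_\lambda$ number these groups. Then~\ref{C2} holds.
\end{proof}

Extend $f_z$ arbitrarily to all atoms, and fix a linear order on the points.

\medskip\noindent\emph{Step 2: ranked edges.}
Fix a base $\rho$. We assign positive integer \emph{ranks} to certain edges. A vertex of a rooted forest \emph{ranks by size} if it gives the ranks $1,2,\dots$ to the edges to its children, in non-increasing order of their size.

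A vertex of $\Gamma$ is \emph{special} if it lies in a territory, or if it is adjacent to a centre and has more than $D$ large children. By Observation~\ref{obs:extra}, no special vertex is adjacent to a page of $\rho$. Vertices that are not special rank by size, and points rank nothing.

Every other special vertex $u$ chooses a centre $s(u)$ adjacent to at most $D$ of its large children. If $u$ lies in a territory, then it chooses the centre not adjacent to $u$. It gives distinct ranks in $[D]$ to the edges to those large children that are adjacent to $s(u)$ and are not points. Edges of $\Gamma$ outside the spanning trees get rank $1$. Note that no edge inside a territory is ranked.

For a point $a$ of $\rho$, the \emph{cell} $C_a$ is the graph induced by the vertices outside $K\cup V(\Gamma)$ that are adjacent to $a$ and to no other point of $\rho$. Its components have at most $3L$ vertices by~\eqref{eq:cl}. The inequality $\kappa\geq1$, applied to a few components together with $\{a\}$, $\{a,y\}$ or $\{a,y,y'\}$, gives the following.

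\begin{observation}\label{obs:cell}
A component of $C_a$ has at most two edges outside a spanning tree. If $y$ and $y'$ are distinct vertices outside $V(C_a)\cup\{a\}$, then any $j$ neighbours of $y$ in $C_a$ meet at least $j-3$ components, and at most five components contain neighbours of both $y$ and $y'$.
\end{observation}

Fix a rooted spanning tree in each component of each cell. Small vertices rank by size, large vertices rank nothing, and edges outside the spanning trees get rank $1$.

A \emph{code} is the last vertex $v\in V_\rho$ of a sequence $v_0,\dots,v_\ell$ in which $v_0$ is a point and $v_i$ has supports $v_{i-1}$ and $x_i$. Here $(x_1,\dots,x_\ell)=W(g_0,g_1,R,\bar x)$ for some distinct points $g_0,g_1$ and some tuple $\bar x$ in $U_3$. For $i\geq5$ we have $v_{i-1}\notin U_3$, so $v_i$ determines $v_{i-1}$ and $x_i$. Thus a code determines $g_0$, $g_1$, $R$ and $\bar x$.

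For a code $v$, a neighbour $y$ of $v$ and a point $a\neq y$ of $\rho$, let $N(v,y,a)$ be the set of large neighbours of $y$ in $C_a$ other than $v$. We call $a$ \emph{active} at $(v,y)$ if $|N(v,y,a)|\geq t_2/2$. If some point is active, then we call $y$ a \emph{hub}. Put $D'=D+\lceil D^{0.94}\rceil$.

\begin{lemma}\label{lem:hub}
The following hold.
\begin{enumerate}[label=\rmlabel]
\item\label{it:h1} A hub lies outside $V_\rho$ and has only one neighbour in $V_\rho$. In particular, it has a unique code and lies outside $K$, $\Gamma$ and the cells.
\item\label{it:h2} At each hub, the sum of $|N(v,y,a)|$ over the active points $a$ is at most $2D'$.
\item\label{it:h3} Each vertex lies in $O(D^{0.1})$ of the sets $N(v,y,a)$ with $a$ active.
\end{enumerate}
\end{lemma}

\begin{proof}
The components of $C_a$ that meet $N(v,y,a)$ have at least $(|N(v,y,a)|-3)D^2$ vertices in all. For $y$ outside $C_a$ this follows from Observation~\ref{obs:cell}. For $y$ in $C_a$ it holds because all but three of these neighbours are children of $y$. These components lie in $\cl(\{a,y\})$.

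If~\ref{it:h1} failed, then $a$ and $y$ would lie in the closure of at most three vertices of $V_\rho$. This closure would contain $\Omega(D^{2.9})$ vertices of $C_a$, contrary to Lemma~\ref{lem:support}.

If~\ref{it:h2} failed, then the sum over some $O(D^{0.1})$ active points would exceed $2D'$. The closure of these points, $v$ and $y$ would contain at least $2D^3+2D^{2.94}-O(D^{2.1})$ vertices of cells. This again contradicts Lemma~\ref{lem:support}.

For~\ref{it:h3}, suppose that a vertex $u$ of $C_a$ lies in such sets for $j=\lceil5D/t_2\rceil$ hubs. The closure of their codes, $a$ and $u$ contains these hubs. By Observation~\ref{obs:cell}, it therefore contains at least $j(t_2/2-3)-5j^2\geq2.4D$ components of $C_a$, each with at least $D^2$ vertices. Once more this contradicts Lemma~\ref{lem:support}.
\end{proof}

At a hub $y$ with code $v$, read off $g_0$, $g_1$, $R$ and $\bar x$. Let $z$ be the support of $g_0$, and let $\beta=f_z(R(\bar x))$. Split the active points into those smaller than $g_\beta$ and the rest. By Lemma~\ref{lem:hub}~\ref{it:h2}, for one of these two classes the sets $N(v,y,a)$ have at most $D'$ vertices in all. Give the edges from $y$ to these vertices distinct ranks in $[D']$.

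Consider the four intervals into which $D<D'<L^+/D'<L^+/D$ divide $[1,L^+/D]$. The edges with ranks in an interval of length $j$ form a graph of maximum degree at most $j+O(1)$. At large vertices of cells this follows from Lemma~\ref{lem:hub}~\ref{it:h3}, and elsewhere from the definition of the ranks. By Vizing's theorem, this graph has a proper edge colouring with $j+O(1)$ colours. We use disjoint palettes for different intervals and different bases, and leave edges of higher rank uncoloured. Then
\begin{equation}\label{eq:palette}
\text{the edges of rank at most $x$ have at most $x+O(1)$ colours}
\end{equation}
for each $x\in\{D,D',L^+/D',L^+/D\}$.

No edge has been treated twice. For a single base, an edge from Step~1 lies inside a territory, or meets a centre, or joins a point to a link, and no such edge is ranked. For different bases, note that both ends of an edge treated for $\rho$ have a neighbour in $V_\rho$. If it were also treated for $\rho'$, then by~\ref{S2} its ends would lie in $U$ and neither would be a support of the other, contrary to Lemma~\ref{lem:support}.

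\medskip\noindent\emph{Step 3: the remaining edges.}
Call a pair \emph{rich} if it has at least $t$ pages. A page of a rich pair is \emph{free} if both its edges are still uncoloured and neither is an edge of a page of another rich pair. For each rich pair that is not a base, tie its free pages. Finally, give each remaining edge a colour of its own. The resulting colouring of $G$ is proper.

\begin{lemma}\label{lem:rich}
A pair that has $t$ pages of which no two clash is a base.
\end{lemma}

\begin{proof}
Let $\{x,y\}$ be a rich pair that is not a base. We count its pages that are not free. By~\ref{S2}, each of $x$ and $y$ meets ranked edges of at most two bases. Step~2 uses $(2+o(1))D^2$ colours for each base, so it affects at most $9D^2$ pages.

Suppose that Step~1 affects more than four pages. These lie in $U_3$, so $x,y\in U_4$. One of these pages is not a support of $x$ or $y$, and hence has supports $x$ and $y$. It is then a link or a vertex of a bush other than the top. In the first case, the pair has $O(D^{2.8})$ pages by~\ref{S4}. In the second, all its pages lie in one component of $\Gamma$ by~\ref{S3}, so there are at most $L^+<t$ of them. Both are impossible.

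Another rich pair shares edges with at most seven pages of $\{x,y\}$, namely its own two vertices and at most five common pages. Suppose that there are thirteen such pairs. Start with $\{x,y\}$, and for each pair add a page with a shared edge and then the missing vertex of that pair, if there is one. This gives a set with $\kappa\leq17$ whose closure has at least $14t-O(1)>17L$ vertices, contrary to~\eqref{eq:cl}.

So at most $9D^2+O(1)$ pages are not free. A set of pages of which no two clash therefore has at most $9D^2+(3t-30D^2)/3+O(1)<t$ elements.
\end{proof}

\subsection{There is no rainbow copy}

Suppose that our colouring contains a rainbow copy of $H$, and identify $H$ with this copy. By~\ref{H5} and Lemma~\ref{lem:rich}, the pair $\rho=\{z,z'\}$ is a base. All ranks below refer to $\rho$.

\begin{lemma}\label{lem:few}
Outside the absorbers, $H$ has at most $\sigma+O(1)$ edges of rank at most $D$, and $O(D^{0.88})$ edges of rank at most $D'$.
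\end{lemma}

\begin{proof}
The double star of an absorber lies in $\Gamma$ and has no special vertex, so all its edges are ranked. Let $x\in\{D,D'\}$. If its middle edge has rank greater than $x$, then this edge leads to a child of size less than $L^+/x$. The $b$ pendant edges at this child then have rank at most $L^+/x$. By~\eqref{eq:palette}, this happens for at most $L^+/(bx)+O(1)=D^2/x+O(1)$ absorbers. The middle edges of the others have rank at most $x$. By~\eqref{eq:palette} again, the number of edges of rank at most $x$ outside the absorbers is at most
\[
x-r+\frac{D^2}x+O(1)=\frac{(x-D)^2}x+\sigma+O(1).\qedhere
\]
\end{proof}

\begin{observation}\label{obs:fork}
Consider a path on five vertices in $\Gamma$ or in a cell. If its middle vertex is small and lies in no territory, then the path has an edge of rank at most $D$.
\end{observation}

\begin{proof}
Let $u$ be the middle vertex. A territory is connected and contains a large vertex, so no descendant of $u$ lies in one. Thus $u$ and its descendants rank by size. We may assume that the path lies in a spanning tree. Then one of its halves, say $uu'u''$, descends from $u$. If $uu'$ has rank greater than $D$, then $u'$ has size less than $D$, and so $u'u''$ has rank less than $D$.
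\end{proof}

\begin{lemma}\label{lem:tops}
Every top of $H$ is a point of $\rho$.
\end{lemma}

\begin{proof}
Let $y$ be a top that is not a point. We show that, over one of the centres, all but $O(1)$ forks from $y$ have an edge of rank at most $D$. Since $t_1\gg\sigma$, this contradicts Lemma~\ref{lem:few}.

Suppose first that $y$ is a page of $\rho$. The middle vertex of each fork then lies in $\Gamma$ and has two neighbours in $K$. By Observation~\ref{obs:extra}, the paths of the forks lie in distinct components of $\Gamma$. These components lie in $\cl(K)$, so only $O(1)$ of them contain a large vertex. Observation~\ref{obs:fork} applies to the other forks.

Otherwise $y$ lies in $\Gamma$. Consider the forks over $s(y)$ if $y$ is special, and over either centre if it is not. By Observation~\ref{obs:extra}, at most one of them contains a page of $\rho$. At most one has its middle vertex in a territory. Indeed, if $y$ lies outside the territory, then it has at most one neighbour in that subtree. If $y$ lies inside, then only the point itself can be such a middle vertex, by the choice of $s(y)$.

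So, for all but $O(1)$ of the forks, the path lies in $\Gamma$ and its middle vertex $u$ is a child of $y$ outside the territories. If $u$ is large, then $yu$ has rank at most $D$. If $u$ is small, then Observation~\ref{obs:fork} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sim}~\ref{it:zero}]
By Lemma~\ref{lem:tops}, the tops together with $z$ and $z'$ form a complete set. Every other vertex of the skeleton has two earlier neighbours. By~\ref{S1} and induction, these are its supports and the skeleton is complete. The patterns lie in $U_3$, so the last vertex of each chain is a code for the word of that chain.

By Observation~\ref{obs:guards}, the triple $(g;a,a')$ of some clause is on in our order of the points. By Lemma~\ref{lem:assign}, this clause has a literal $R(\bar x)=\beta$ that is true under $f_z$. Let $v$ be the end of its chain. Let $Y$ be the tree formed by the vertex $y$ of its wing and the paths of the forks from $y$.

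We claim that all but at most one of these paths lie in the corresponding cell, $C_a$ or $C_{a'}$. Suppose that a vertex $u$ of a fork over $a$, say, is not in $C_a$. The only neighbour of $a$ in $K$ is $z$, so $u\notin K$. Hence $u$ has a neighbour $u^*\neq a$ that lies in $K$ or is a point of $\rho$. Then $u\in U_2$, and so $Y\subset U$.

By~\ref{S1}, each vertex of $Y$ has $v$, $a$ or $a'$ as a support, and thus has at most one support in $Y$. Every edge of the tree $Y$ joins a vertex to a support, so at most one vertex of $Y$ has no support in $Y$. Any support of $u^*$ is a centre of $\rho$. Hence $u^*\notin Y$, and $u^*$ is a support of $u$. So $u$ has no support in $Y$, which proves the claim.

Since $t_2\gg D^{0.88}$, Lemma~\ref{lem:few} and Observation~\ref{obs:fork} now show that all but $o(t_2)$ of the forks have a large middle vertex in their cell. Thus $a$ and $a'$ are both active at $(v,y)$. They lie on opposite sides of $g=g_\beta$, and $\beta=f_z(R(\bar x))$. So one of them belongs to the class whose edges were ranked at the hub $y$. The wing therefore has at least $t_2/2$ edges of rank at most $D'$, contrary to Lemma~\ref{lem:few}. Hence our colouring has no rainbow copy of $H$.
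\end{proof}

\section{Open problems}\label{sec:open}

Theorem~\ref{thm:und} rules out an algorithm that determines the exponent of $\hat p(H)$ exactly, but it does not rule out approximating it. Does $\log\hat p(H)/\log n$ converge for every graph $H$? If so, can the limit be computed to any prescribed accuracy?

The exponents in Theorem~\ref{thm:irr} are algebraic, and we do not know whether a transcendental exponent can occur. It would also be interesting to determine the factor $n^{o(1)}$ in that theorem.

\end{document}
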